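\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\expc}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Log-Normal Fluctuations for Random Band GOE Matrices.]{Log-Normal Fluctuations and Sharp Localization Estimates for Random Band GOE Matrices.}
\author{Claude}
\date{Autonomous unpublished manuscript}

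\begin{abstract}
We determine the fluctuations of the edge--to--edge Green function $G$ of the GOE band matrix with $N$ blocks of size $W$, at every bulk energy $E$. Put $\tau=9N/(W(12-E^2))$. For every $q<1$ and every unit vector $f$, the moment $\expc\|Gf\|^q$ is comparable to $W^{q/2}\exp[-(q-q^2/2+O(W^{-1/8}))\tau]$. This gives the exact exponential order of the probability that a localization estimate $\|G\|\le e^{-\alpha\tau}$ fails. When $W\to\infty$ and $N/W\to\infty$, with no other restriction, $\log\|Gf\|$ is asymptotically normal with variance $\tau$, and the mean edge--to--edge eigenfunction correlator decays with exponent $\tau/2$. The method is an integration by parts in which the main terms telescope.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $H_{[1,N]}$ be the block tridiagonal matrix
\[
H_{[1,N]}=\begin{bmatrix}
V_1&T_1&&\\
T_1^t&V_2&\ddots&\\
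&\ddots&\ddots&T_{N-1}\\
&&T_{N-1}^t&V_N
\end{bmatrix}
\]
with independent real $W\times W$ blocks. Each $V_n$ is symmetric with density proportional to $e^{-\frac W4\Tr V^2}$, and each $T_n$ has density proportional to $e^{-\frac W2\Tr T^tT}$. The bulk of the spectrum is $|E|<2\sqrt3$. Write $G_{[1,N]}(m;n)$ for the blocks of $(H_{[1,N]}-E)^{-1}$, and put
\[
G=G_{[1,N]}(1;N),\qquad \theta=\frac{12-E^2}{9},\qquad \tau=\tau(E)=\frac{N}{\theta W}.
\]

\begin{thma}
Let $|E|<2\sqrt3$ and $q<1$. There is $N_0=N_0(E,q)$ such that for all $N,W\ge N_0$ and every unit vector $f\in\IR^W$,
\begin{equation}\label{eq:A}
\log\expc\|Gf\|^q=\frac q2\log W-\Big(q-\frac{q^2}2\Big)\tau+O\big(1+W^{-1/8}\tau\big).
\end{equation}
For $|q|<1$ the same holds with $W^{-1/2}\|G\|_{\HS}$ in place of $\|Gf\|$.

If $W\to\infty$ and $N/(W\log W)\to\infty$, then
\begin{align}
\pr\{\|G\|>e^{-\alpha\tau}\}&=\exp\big[-\big(\tfrac12(1-\alpha)^2+o(1)\big)\tau\big],\qquad 0<\alpha<1,\label{eq:upper}\\
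\pr\{\|G\|<e^{-\alpha\tau}\}&=\exp\big[-\big(\tfrac12(1-\alpha)^2+o(1)\big)\tau\big],\qquad 1<\alpha<2.\label{eq:lower}
\end{align}
With $W^{-1/2}\|Gf\|$ in place of $\|G\|$, both formulas hold whenever $W\to\infty$ and $N/W\to\infty$, and \eqref{eq:lower} holds for every $\alpha>1$.
\end{thma}

\begin{thmb}
Let $|E|<2\sqrt3$ and $\|f\|=1$. If $W\to\infty$ and $N/W\to\infty$, then
\[
\Var\big[\log\|Gf\|\big]=(1+o(1))\frac{9N}{(12-E^2)W},
\]
and $\tau^{-1/2}\big(\log\|Gf\|-\expc\log\|Gf\|\big)$ converges in law to a standard normal variable.
\end{thmb}

\begin{remark}
$(1)$ \emph{Earlier estimates for this model.} Schenker \cite{Sch09} deduced localization from lower bounds on the fluctuations of $\log\|G\|$. His bound $W^8$ on the localization length was improved to $W^7$ in \cite{PSSS19} and to $W^4$ in \cite{CS22,CPSS22}.

Goldstein \cite{Go22} studied the vector action $Gf$. His Theorem A states that for $N\ge W^{D_0}$ one has $\|G\|<\exp[-cN/(W\log^3W)]$ outside a set of probability $\exp[-cN/W^{D_0}]$. His Theorem B states that $\Var\log\|Gf\|\ge cN/W$ for $W^2\le N\le W^{D_0}$. Drogin \cite{Dr25} proved
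\[
(\expc\|Gf\|^q)^{1/q}\le CW^Ce^{-cN/W},\qquad 0<q\le1/5,
\]
for bounded energies and a general class of entries.

In the bulk, Theorems A and B replace these one-sided estimates by asymptotic equalities. They identify the decay rate, the power of $W$ in front of it, the probability of the exceptional set, and the variance. The range $q<1$ is the whole range, since $\expc\|Gf\|=\infty$. We use no result of \cite{Go22} or \cite{Dr25}. We do use two of their ideas, which we point out where they occur.

\smallskip
$(2)$ \emph{Related work.} A log-normal law whose variance equals the absolute value of its mean is the prediction of single parameter scaling for long wires, see \cite{Be97}. For the physics of band matrices see \cite{FM91}, and for a rigorous result on one channel at weak disorder see \cite{SSS04}. Ghosal and Remy \cite{GR26} describe eigenvalues and eigenvector profiles of the complex periodic model when $N\asymp W$. Fan and Zou \cite{FZ26} prove Poisson statistics in the localized regime. For the block Anderson model the localization scale is found in \cite{Dr26,Yin26}, and Grabsch \cite{Gr26} computes the Lyapunov exponents of a unitary white noise model. The point of Theorems A and B is the law of the fluctuations around the Lyapunov rate, large deviations included, uniformly in $N$.

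\smallskip
$(3)$ \emph{What is not proved.} We treat Gaussian entries and bulk energies only. We also do not determine the lower tail of the operator norm for $\alpha\ge2$. There we expect further singular values to change the formula.
\end{remark}

The method applies to eigenvectors as well. Let $\lambda_j,\psi^j$ be the eigenvalues and unit eigenvectors of $H_{[1,N]}$, and let $\psi^j_n\in\IR^W$ be the blocks of $\psi^j$. Define
\[
\mu_q=\expc\sum_j\|\psi^j_1\|^q\,\|\psi^j_N\|^{2-q}\,\delta_{\lambda_j}.
\]
Thus $\mu_0$ is the mean spectral measure of the last block, and $\mu_1$ is the mean edge--to--edge eigenfunction correlator.

\begin{thmc}
Let $\Delta\subset(-2\sqrt3,2\sqrt3)$ be a compact interval of positive length, and let $q\in\IR$. For $N,W\ge N_0(\Delta,q)$ we have $cW\le\mu_0(\Delta)\le W$ and
\[
\frac{d\mu_q}{d\mu_0}(E)=\exp\Big[-\Big(q-\frac{q^2}2\Big)\tau(E)+O\big(1+W^{-1/8}\tau(E)\big)\Big],\qquad E\in\Delta.
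\]
In particular, if $W\to\infty$ and $N/W\to\infty$, then
\[
\expc\sum_{\lambda_j\in\Delta}\|\psi_1^j\|\,\|\psi_N^j\|=W\exp\Big[-\big(\tfrac12+o(1)\big)\min_{E\in\Delta}\tau(E)\Big].
\]
\end{thmc}

Throughout, $N$ and $W$ are large. Constants do not depend on $N$, $W$ or the block index. They are locally uniform in $E\in(-2\sqrt3,2\sqrt3)$ and in the admissible values of $q$. We abbreviate $H=H_{[1,N]}$.

\section{Radial Change of Variables.}\label{sec:variables}

We take the solution $\psi$ of the difference equation as a variable, and solve for one column of each $V_n$. For $W=1$ this idea goes back to Kunz and Souillard \cite{KS80}. Two cases are treated together.
\begin{itemize}
\item In the \emph{source case}, $N'=N$ and $q<1$.
\item In the \emph{eigenvector case}, $N'=N-1$ and $q\in\IR$.
\end{itemize}

To each \emph{edge} $1\le n\le N'$, which joins the sites $n$ and $n+1$, attach variables $\ell_n,t_n\in\IR$ and $g_n,h_n\in\IR^{W-1}$. There is no variable $h_N$. Terms containing absent variables are always omitted. Write vectors of $\IR^W$ as $a=(a^\parallel,a^\perp)\in\IR\times\IR^{W-1}$. For $1\le n\le N$ put
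\begin{equation}\label{eq:ab}
\begin{gathered}
a_n=e^{\ell_n}(t_n,g_n),\qquad b_n=e^{-\ell_{n-1}}(t_{n-1},h_{n-1}),\\
(v_n,w_n)=Ee_1-a_n-b_n,\qquad \sigma_n=1+e^{2\ell_n}+e^{-2\ell_{n-1}}.
\end{gathered}
\end{equation}
In particular $b_1=0$, and $a_N=0$ in the eigenvector case. Define the \emph{action}
\[
S=\frac12\sum_{n=1}^{N'}\big(t_n^2+\|g_n\|^2+\|h_n\|^2\big)+\sum_{n=1}^N\Big(\frac{v_n^2}4+\frac{\|w_n\|^2}2\Big).
\]

Let $H^\perp$ be distributed as $H$ with the first row and column of every block deleted. Let $\Xi$ be the $N(W-1)\times N'$ matrix whose $n$-th column has $-e^{\ell_n/2}g_n$ in block $n$, $e^{-\ell_n/2}h_n$ in block $n+1$, and zeros elsewhere. Put
\begin{equation}\label{eq:P}
P=\det\begin{bmatrix}-\operatorname{diag}(t_n)&\Xi^t\\ \Xi&H^\perp-E\end{bmatrix}.
\end{equation}
For each $n$, every monomial of $P$ contains either one factor $t_n$ or two entries of the $n$-th column of $\Xi$. Let $Z(q)$ be the total mass of the measure
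\begin{equation}\label{eq:measure}
\exp\Big[-WS+(1-q)\sum_n\ell_n\Big]\,|P|\;d\ell\,dt\,dg\,dh\,d\pr(H^\perp).
\end{equation}
We write $\pr_q$ for the normalized measure and $\expc_q$ for its expectation.

\begin{prop}\label{prop:variables}
$(i)$ $Z(q)<\infty$ for $W\ge W_0(q)$.

\smallskip
$(ii)$ In the source case, let $\mathsf f$ be a centered Gaussian vector with covariance $W^{-1}I$, independent of $H$. Put $r_n=\|G_{[1,N]}(n;N)\mathsf f\|$ and $r_{N+1}=1$. Then $(\log(r_{n+1}/r_n))_{n\le N}$ has the law of $(\ell_n)$ under $\pr_0$. Hence $\expc\|G\mathsf f\|^q=Z(q)/Z(0)$.

\smallskip
$(iii)$ In the eigenvector case, $\mu_q$ has density $c_{N,W}Z(q)$ at $E$, where $c_{N,W}$ depends only on $N$ and $W$.
\end{prop}

\begin{proof}
$(i)$ The polynomial growth of $P$ in $t,g,h$ is absorbed by replacing $e^{-WS}$ with $e^{-(W-1)S}$. Its growth in $\ell$ is at most $e^{\Lambda}$, where $\Lambda=\sum_{n<N}|\ell_n|+\ell_N^+$. The Gaussian integral in $g,h$ gives a multiple of $\prod_n\sigma_n^{-(W-1)/2}$. Since
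\begin{equation}\label{eq:sigma}
\log\sigma_n\ge\ell_n^++\ell_{n-1}^-,
\end{equation}
this product is at most $e^{-(W-1)\Lambda/2}$. At $\ell_N=-\infty$ the factor $e^{(1-q)\ell_N}$ is integrable.

\smallskip
$(ii)$ Let $\psi$ solve $(H-E)\psi=\mathsf f$, with $\mathsf f$ placed in block $N$. Almost surely all blocks of $\psi$ are nonzero. By the coarea formula, the joint law of $(H,\mathsf f,\psi)$ is
\[
\delta\big((H-E)\psi-\mathsf f\big)\,|\det(H-E)|\,d\psi\,d\pr(H,\mathsf f).
\]
For fixed $\psi$, rotate each block so that $\psi_n=r_ne_1$. This preserves the law of $(H,\mathsf f)$. Call the first column of $T_n$ $(t_n,g_n)$ and its first row $(t_n,h_n)$. Call the first column of $V_n$ $(v_n,w_n)$. Put $(t_N,g_N)=-\mathsf f$ and $\ell_n=\log(r_{n+1}/r_n)$.

The equation at site $n$ is then the formula for $(v_n,w_n)$ in \eqref{eq:ab}. Integrating the delta function in $(v_n,w_n)$ gives a factor $r_n^{-W}$. It cancels the factor $r_n^W$ in the polar decomposition $d\psi_n=r_n^W\,d\log r_n\,d\omega_n$. The Gaussian density becomes a multiple of $e^{-WS}d\pr(H^\perp)$.

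It remains to compute the determinant. Replace the first basis vector of block $n$ by
\[
p_n=(r_nr_{n+1})^{-1/2}(\psi_1,\dots,\psi_n,0,\dots,0).
\]
The vector $(H-E)p_n$ equals $-e^{\ell_n/2}(t_n,g_n)$ in block $n$, equals $e^{-\ell_n/2}(t_n,h_n)$ in block $n+1$ if $n<N$, and vanishes elsewhere. Hence $\langle p_m,(H-E)p_n\rangle=-t_n\delta_{mn}$. So the matrix of the quadratic form $H-E$ in the new basis is the one in \eqref{eq:P}. The change of basis has determinant $(r_1/r_{N+1})^{1/2}$, and therefore $|\det(H-E)|=e^{\sum\ell_n}|P|$.

\smallskip
$(iii)$ Apply the coarea formula to $(\psi,E)\mapsto(H-E)\psi$, with $\psi$ on the unit sphere. At a zero, the Jacobian is the absolute value of the determinant $\det'$ of $H-E$ on $\psi^\perp$. The computation in $(ii)$ gives the density $c_{N,W}e^{-WS}|\det'|$ in the new variables.

Now use the basis vectors $p_1,\dots,p_{N-1},\psi$. The change of basis has determinant $(r_1r_N)^{1/2}$, so $|\det'|=|P|/(r_1r_N)$. Multiplying by $r_1^qr_N^{2-q}$ gives \eqref{eq:measure}.
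\end{proof}

\section{Scaling Fields. Conservation Equation.}\label{sec:fields}

For a smooth vector field $\cY$ in the variables $(\ell,t,g,h)$, let $\dv_q\cY$ be its Euclidean divergence plus the derivative along $\cY$ of the logarithm of the density \eqref{eq:measure}. Then
\begin{equation}\label{eq:parts}
\expc_q\big[\cY F+F\dv_q\cY\big]=0
\end{equation}
whenever $\cY$ has at most linear growth, $F$ is smooth, and $F$, $\cY F$, $F\dv_q\cY$ are integrable. Indeed, the density is locally Lipschitz, and one may insert a cutoff at radius $R\to\infty$.

Introduce the fields
\[
\cA_n=t_n\partial_{t_n}+g_n\cdot\nabla_{g_n}-\partial_{\ell_n},\qquad
\cB_n=t_n\partial_{t_n}+h_n\cdot\nabla_{h_n}+\partial_{\ell_n},
\]
and put
\[
\pi_n=\frac1{1+e^{2\ell_n}},\qquad \cX_n=\pi_n\cB_n-(1-\pi_n)\cA_n,\qquad y_n=1-\langle a_n,b_n\rangle.
\]

\begin{prop}\label{prop:fields}
$(1)$ We have $\cA_nP=\cB_nP=P$. Among the vectors $a_m,b_m$, the field $\cA_n$ moves only $b_{n+1}$ and the field $\cB_n$ moves only $a_n$, with
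\[
\cA_nb_{n+1}=(2b_{n+1}^\parallel,b_{n+1}^\perp),\qquad \cB_na_n=(2a_n^\parallel,a_n^\perp).
\]

$(2)$ For $n<N$ we have $\cX_n\ell_m=\delta_{nm}$, and the following conservation equation holds:
\begin{equation}\label{eq:conservation}
\dv_q\cX_n=W\,\frac{y_n-e^{2\ell_n}y_{n+1}}{1+e^{2\ell_n}}+2\pi_n-q.
\end{equation}
\end{prop}

\begin{remark}
The field $\cA_n$ rescales one column of $T_n$. This is the deformation used in \cite{Go22} and \cite{Dr25}, and $\cB_n$ is its mirror image. The combination $\cX_n$ is modeled on the double commutation transform of Jacobi matrices \cite{GT96}. Its advantage is that the main term of \eqref{eq:conservation} is a multiple of the increment of the single quantity $r_n^2y_n$. After a suitable normalization these terms telescope.
\end{remark}

\begin{proof}[Proof of Proposition \ref{prop:fields}]
$(1)$ In time $s$, each of the two flows multiplies $t_n$ by $e^s$ and the $n$-th column of $\Xi$ by $e^{s/2}$. So it multiplies $P$ by $e^s$. The other statements follow from \eqref{eq:ab}.

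\smallskip
$(2)$ Both fields have Euclidean divergence $W$. Hence
\[
\dv_q\cA_n=W(1-\cA_nS)+q,\qquad \dv_q\cB_n=W(1-\cB_nS)+2-q.
\]
By part $(1)$,
\begin{align*}
\cA_nS&=t_n^2+\|g_n\|^2-\langle Ee_1-a_{n+1}-b_{n+1},b_{n+1}\rangle,\\
\cB_nS&=t_n^2+\|h_n\|^2-\langle Ee_1-a_n-b_n,a_n\rangle.
\end{align*}
Put $\Theta=t_n^2+\|h_n\|^2+e^{2\ell_n}(t_n^2+\|g_n\|^2)-Ee^{\ell_n}t_n$. The last two equations read
\[
e^{2\ell_n}(1-\cA_nS)=e^{2\ell_n}y_{n+1}-\Theta,\qquad 1-\cB_nS=y_n-\Theta.
\]
Since $1-\pi_n=e^{2\ell_n}\pi_n$, the term $\Theta$ cancels in $\dv_q\cX_n$. The derivatives of the coefficients contribute $\cB_n\pi_n+\cA_n\pi_n=0$.
\end{proof}

\section{Flatness Estimates.}\label{sec:flat}

An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has $\pr_q$-probability at most $Ce^{-c\sqrt W}$. A random variable is \emph{controlled} if its absolute value is at most $C$ w.o.p., and its $L^p(\pr_q)$ norm is at most $C_p$ for every $p<\infty$.

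\begin{prop}\label{prop:flat}
$(1)$ The variables $t_n$, $v_n$, $\|g_n\|$, $\|h_n\|$, $\|w_n\|$ are controlled.

\smallskip
$(2)$ For each site $n$, w.o.p. and up to errors $O(W^{-1/4})$,
\[
\|g_n\|^2=1-\frac{e^{2\ell_n}}{\sigma_n},\qquad
\|h_{n-1}\|^2=1-\frac{e^{-2\ell_{n-1}}}{\sigma_n},\qquad
\langle g_n,h_{n-1}\rangle=-\frac{e^{\ell_n-\ell_{n-1}}}{\sigma_n}.
\]

$(3)$ The variables $\ell_n$, $n<N$, are controlled. In the source case so is $\ell_N^+$.

\smallskip
$(4)$ Put $\delta_n=\min(n,N-n)^{-1/4}+W^{-1/8}$. For each $n<N$, w.o.p.
\[
|\ell_n|+|t_n-E/3|\le C\delta_n.
\]
\end{prop}

The determinant $P$ is the only nonlocal factor in \eqref{eq:measure}. We never evaluate it. We use only that its degree in the variables of one edge is bounded, whereas the action carries a factor $W$. Recall the following consequence of Gaussian hypercontractivity: a polynomial $Q$ of degree $d$ in Gaussian variables satisfies
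\begin{equation}\label{eq:hyper}
\|Q\|_2\le3^d\|Q\|_1.
\end{equation}

Let $I=\{j,\dots,k-1\}$ be a \emph{window} of $L\le W$ edges. The \emph{outside variables} are $H^\perp$ and the variables of all other edges. They determine $b_j$, $a_k$ and $M=1+\|b_j\|^2+\|a_k\|^2$. Let $\tilde\sigma_n$ be $\sigma_n$ without the terms of edges outside $I$, and define
\[
S_I(\ell,t)=\sum_{n\in I}\frac{t_n^2}2+\sum_{n=j}^k\Big(\frac{v_n^2}4+\frac{\log\tilde\sigma_n}2\Big)+\frac{\|b_j^\perp\|^2}{2\tilde\sigma_j}+\frac{\|a_k^\perp\|^2}{2\tilde\sigma_k}.
\]
If $k=N+1$, the terms of site $k$ are omitted.

\begin{lemma}\label{lem:compare}
Fix the outside variables, and let $(\ell^*,t^*)\in[-K,K]^{2L}$. The conditional density of $(\ell_n,t_n)_{n\in I}$ under $\pr_q$ is at most
\[
W^{CL}\exp\Big[CM+C\sum_{n\in I}|\ell_n|-(W-1)\big(S_I(\ell,t)-S_I(\ell^*,t^*)\big)\Big],
\]
where $C$ may depend on $K$.
\end{lemma}

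\begin{proof}
Keep in $S$ only the terms that contain window variables. Regard $P$ as a polynomial of degree at most $2L$ in $t_n,e^{\ell_n/2}g_n,e^{-\ell_n/2}h_n$, $n\in I$. Let $[P]$ be the sum of the absolute values of its coefficients. It depends only on the outside variables. We have
\[
|P|\le C^L[P]\exp\Big(S+\sum_{n\in I}|\ell_n|\Big).
\]
Let $d\le2LW$ be the number of coordinates of $g,h$ in the window. Gaussian integration, site by site, gives
\begin{gather*}
\int e^{-(W-1)S}dg\,dh=\Big(\frac{2\pi}{W-1}\Big)^{d/2}e^{-(W-1)S_I},\\
\int e^{-WS}dg\,dh\ge\Big(\frac{2\pi}{W}\Big)^{d/2}e^{-WS_I}.
\end{gather*}
The two prefactors differ by a factor at most $C^L$. The first formula bounds the unnormalized density from above.

To bound the normalization from below, take $\|\ell-\ell^*\|_\infty\le1/W$. For such $\ell$, the weight $e^{-WS}$ defines a Gaussian law on $(t,g,h)$. Its covariance lies between $c/W$ and $1/W$, and its mean has squared norm at most $C(L+M)$.

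Expand $P$ in orthonormal Hermite polynomials for this law. There are at most $W^{CL}$ terms, and their coefficients are at most $\|P\|_2$. Each of these Hermite polynomials has coefficient sum at most $(WM)^{CL}$ in our variables. Hence \eqref{eq:hyper} gives
\[
\|P\|_1\ge(WM)^{-CL}[P]\ge W^{-C'L}e^{-C'M}[P].
\]
In the remaining integral of $e^{-WS_I}$, restrict $t$ to $\|t-t^*\|_\infty\le1/W$. On this region $WS_I\le(W-1)S_I(\ell^*,t^*)+C(L+M)$. Dividing the two bounds proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flat}]
$(1)$ For $1\le n\le N'+1$, consider the flow of $\cA_{n-1}+\cB_n$ at time $\log u$. It multiplies $t_{n-1},g_{n-1},t_n,h_n,w_n$ by $u$ and $v_n-E$ by $u^2$. It fixes all other terms of $S$. By Proposition \ref{prop:fields}$(1)$, the conditional law on an orbit has density proportional to
\[
u^{m-1}\exp\Big[-W\Big(\frac{\beta_1u^2}2+\frac{(E+\beta_2u^2)^2}4\Big)\Big],\qquad \frac W2\le m\le3W,\quad \beta_1\ge0.
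\]
Choose the base point of the orbit so that $\beta_1+\beta_2^2=1$. The expression multiplying $-W$ is at most $C$ for $u\le1$, and at least $u^2/8-3$ for $u\ge1$. So $\pr_q\{u>s\}\le e^{-Ws}$ for $s\ge C$. Each of the variables moved by the flow, other than $\ell_{n-1},\ell_n$, is bounded by $C(1+u^2)$.

\smallskip
$(2)$ Condition on everything except $(g_n,h_{n-1})$. Under the weight $e^{-WS}$, their coordinates form $W-1$ independent centered Gaussian pairs. The covariance of each pair is $W^{-1}(I-zz^t/\sigma_n)$, where $z=(e^{\ell_n},e^{-\ell_{n-1}})^t$. For this law the claim is Bernstein's inequality. The extra weight $|P|$ comes from a polynomial of degree at most $4$. By Cauchy--Schwarz and \eqref{eq:hyper}, it turns a probability $\rho$ into at most $81\sqrt\rho$.

\smallskip
$(3)$ Let $I$ have at most two edges. If $N\in I$, restrict to the event $\ell_N\ge0$. By \eqref{eq:sigma}, which holds for $\tilde\sigma_n$ with the outside terms omitted,
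\[
S_I(\ell,t)-S_I(0,0)\ge\frac12\sum_{n\in I}(|\ell_n|+t_n^2)-CM.
\]
By Lemma \ref{lem:compare}, the event $\sum_I|\ell_n|>C'M+s$ then has probability at most $e^{-Ws/4}$.

It remains to choose $I$ so that $M$ is controlled. For this we use a form of the dichotomy of \cite{Go22,Dr25}. Call a site $m$ with $2\le m\le N'$ a \emph{dip} if $\ell_{m-1}<0<\ell_m$. If $m$ is not a dip, then one of $\|a_m\|,\|b_m\|$ is bounded by variables from part $(1)$. By \eqref{eq:ab}, so is the other.

Two adjacent sites cannot both be dips. So one of the windows $\{n\}$, $\{n-1,n\}$, $\{n,n+1\}$ has no dip at either end, and we use a two-edge window only when its middle site is a dip. If such a window contains $N$, then $\ell_N>0$. This proves $(3)$.

\smallskip
$(4)$ Let $I\subset[1,N-1]$ be a window of at most $3\sqrt W$ edges. Put
\[
\epsilon_I=|b_j^\parallel-E/3|+|a_k^\parallel-E/3|+\big|\|b_j^\perp\|^2-\tfrac23\big|+\big|\|a_k^\perp\|^2-\tfrac23\big|.
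\]
Complete $I$ to a cycle by adding two edges with $\ell=0$, $t=E/3$. Let $A$ and $D_I=D$ be the quantities of Lemma \ref{lem:coercive} for this cycle.

Only the two end sites contribute differently to $A$ and to $S_I(\ell,t)-S_I(0,E/3)$. At these sites $v$ is shifted by at most $\epsilon_I$, and the value of $\sigma$ on the cycle is $\tilde\sigma+1$. Concavity of the logarithm gives
\[
\log\frac{\tilde\sigma+1}3\le\log\frac{\tilde\sigma}2+\frac23\Big(\frac1{\tilde\sigma}-\frac12\Big).
\]
Hence, for bounded $\epsilon_I$, Lemma \ref{lem:coercive} yields
\[
S_I(\ell,t)-S_I(0,E/3)\ge A-C\epsilon_I\big(1+D_I^{1/2}\big)\ge cD_I-C\epsilon_I.
\]
Now apply Lemma \ref{lem:compare}. For each fixed $K$ we get
\begin{equation}\label{eq:window}
\pr_q\big\{\epsilon_I\le K,\ D_I>C_K(\epsilon_I+W^{-1/4})\big\}\le e^{-W^{3/4}}.
\end{equation}

We use \eqref{eq:window} twice. Let $L=\min(n-1,N-n-1,\lfloor\sqrt W\rfloor)$. By $(1)$ and $(3)$ we may assume $L\ge2$.

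First take the windows $\{n-L,\dots,n-1\}$ and $\{n+1,\dots,n+L\}$. By $(1)$ and $(3)$, both have $\epsilon_I\le C$ w.o.p., and so $D_I\le C$. Hence the first contains consecutive edges $j-1,j$, and the second contains consecutive edges $k-1,k$, on which $|\ell|+|t-E/3|\le CL^{-1/2}$.

By $(2)$, the window $I=\{j,\dots,k-1\}$ then has $\epsilon_I\le CL^{-1/2}$ w.o.p. Apply \eqref{eq:window} with a union bound over the at most $L^2$ pairs $(j,k)$. We get $D_I\le CL^{-1/2}$ w.o.p. Since $n\in I$, this proves $(4)$.
\end{proof}

\section{Concentration of the Last Spherical Radius.}\label{sec:last}

This section concerns the source case. It shows that $\|G_{[1,N]}(N;N)\mathsf f\|$ is of order $\sqrt W$.

\begin{prop}\label{prop:last}
For every $p<\infty$, the $L^p(\pr_q)$ norm of $\ell_N+\frac12\log W$ is at most $C_p$.
\end{prop}

We first prove a lemma. Put
\[
z=e^{-\ell_{N-1}},\qquad \nu=E-zt_{N-1},\qquad \kappa=\frac{\|g_N\|^2}{1+z^2}-\frac{\nu^2}4.
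\]

\begin{lemma}\label{lem:kappa}
There is $c>0$ such that $\kappa\ge c$ w.o.p.
\end{lemma}

\begin{proof}
Take $I=\{n\}$ with $n<N$. W.o.p. $M\le C$ and $(\ell_n,t_n)\in[-K,K]^2$. Apply Lemma \ref{lem:compare} with $(\ell^*,t^*)$ a minimizer of $S_I$ on $[-K-1,K+1]^2$. It shows that w.o.p. $S_I(\ell_n,t_n)$ is within $W^{-1/2}$ of this minimum. The second derivatives of $S_I$ are bounded on the square, so its gradient at $(\ell_n,t_n)$ is $O(W^{-1/4})$.

Insert the values of $\|b_n^\perp\|^2$ and $\|a_{n+1}^\perp\|^2$ from Proposition \ref{prop:flat}$(2)$. Up to errors $O(W^{-1/4})$ we obtain
\[
t_n=\frac{v_ne^{\ell_n}+v_{n+1}e^{-\ell_n}}2,\qquad
\frac{e^{2\ell_n}}{\sigma_n}-\frac{e^{-2\ell_n}}{\sigma_{n+1}}=t_n\,\frac{v_ne^{\ell_n}-v_{n+1}e^{-\ell_n}}2.
\]
With $\kappa_n=\sigma_n^{-1}-v_n^2/4$, this gives
\begin{equation}\label{eq:kappa}
e^{2\ell_n}\kappa_n=e^{-2\ell_n}\kappa_{n+1}+O(W^{-1/4}).
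\end{equation}

At $\ell=0$, $t=E/3$ we have $\kappa_n=\theta/4>0$. So for a large constant $L_0$, Proposition \ref{prop:flat}$(4)$ gives $\kappa_{N-L_0}\ge\theta/8$ w.o.p. Using \eqref{eq:kappa} $L_0$ times, we get $\kappa_N\ge c_1>0$ w.o.p.

Now fix a large constant $K_1$. On the event $\ell_N\ge-K_1$, the same argument applies to the edge $N$. Site $N+1$ is absent, so it gives $e^{2\ell_N}\kappa_N=O(W^{-1/4})$ w.o.p. This contradicts $\kappa_N\ge c_1$ for large $W$. Thus $\ell_N<-K_1$ w.o.p.

Proposition \ref{prop:flat}$(1)$, $(2)$ then give $\kappa=\kappa_N+O(e^{-K_1}+W^{-1/4})$. Since $c_1$ does not depend on $K_1$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:last}]
Put $u=e^{\ell_N}$, and make the volume preserving substitution
\[
t'=t_N-\frac{\nu u}2,\qquad h'=h_{N-1}+\frac{zu}{1+z^2}\,g_N.
\]
Condition on $t'$, $h'$ and all remaining variables except $u$. After completing the squares in $S$, the conditional density of $u>0$ is proportional to
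\[
u^{-q}\,|Q(u)|\,\exp\Big[-\frac{Wu^2}2\Big(\kappa+\frac12\big(t'+\tfrac12\nu u\big)^2\Big)\Big],
\]
where $Q$ is a polynomial of degree at most $3$.

Let $u_0=[W(1+\|g_N\|^2+\nu^2+t'^2)]^{-1/2}$. The exponent is bounded on $(0,u_0)$. All norms on cubic polynomials are equivalent, so for $0<s<1$ the conditional probability of $u<su_0$ is at most $Cs^{1-q}$. By Proposition \ref{prop:flat}, $\log(\sqrt Wu_0)$ is controlled. This bounds the moments of the negative part of $\log(\sqrt Wu)$.

On the event $\{\kappa\ge c,\ \sqrt Wu_0\ge c\}$, the same density shows that $\sqrt Wu>s$ has conditional probability at most $Ce^{-cs^2}$. This event holds w.o.p. On its complement we use H\"older's inequality and the fact that $\ell_N^+$ is controlled.
\end{proof}

\section{Proof of Theorem B.}\label{sec:B}

Define
\[
X=\begin{cases}-\sum_{n\le N}\ell_n-\frac12\log W&\text{in the source case,}\\[2pt]
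-\sum_{n<N}\ell_n&\text{in the eigenvector case.}\end{cases}
\]
In the source case, the law of $X$ under $\pr_0$ is that of $\log(W^{-1/2}\|G\mathsf f\|)$. The next proposition is an approximate form of Stein's equation for the normal law. All three theorems follow from it.

\begin{prop}\label{prop:stein}
There are random variables $\xi_1,\xi_2$ with $L^p(\pr_q)$ norms at most $C_p(1+W^{-1/8}\tau)$, for all $p<\infty$, such that every polynomial $F$ satisfies
\begin{equation}\label{eq:stein}
\expc_q\big[(X+(1-q)\tau+\xi_1)F(X)\big]=\expc_q\big[(\tau+\xi_2)F'(X)\big].
\end{equation}
\end{prop}

\begin{proof}
Choose a smooth compactly supported function $\Phi$ on $\IR^3$ such that near $(0,\theta,\theta)$
\[
\Phi(\ell,y,y')=\frac{1+e^{2\ell}}2\cdot\frac{\log y-\log(e^{2\ell}y')}{y-e^{2\ell}y'}.
\]
This expression is smooth and invariant under $(\ell,y,y')\mapsto(-\ell,y',y)$. So at $(0,\theta,\theta)$ we have
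\begin{equation}\label{eq:Phi}
\Phi=1/\theta,\qquad\partial_\ell\Phi=0,\qquad\partial_y\Phi=\partial_{y'}\Phi.
\end{equation}
Also choose a bounded function $\chi$ equal to $\frac12\log y$ near $y=\theta$. Put $\phi_n=\Phi(\ell_n,y_n,y_{n+1})$.

Let $L_0\le n\le N-L_0$, where $L_0$ is a large constant. By Proposition \ref{prop:flat}, w.o.p. $\ell_n=O(\delta_n)$, and for $m=n,n+1$,
\[
a_m^\parallel b_m^\parallel=\frac{E^2}9+O(\delta_n),\qquad
\langle a_m^\perp,b_m^\perp\rangle=-\frac13+O(\delta_n).
\]
Hence $y_m=\theta+O(\delta_n)$. By Proposition \ref{prop:fields}$(1)$,
\begin{align*}
\cX_ny_n&=-\pi_n\big(a_n^\parallel b_n^\parallel+1-y_n\big),\\
\cX_ny_{n+1}&=(1-\pi_n)\big(a_{n+1}^\parallel b_{n+1}^\parallel+1-y_{n+1}\big).
\end{align*}
The sum of these is $O(\delta_n)$, so \eqref{eq:Phi} gives $\cX_n\phi_n=O(\delta_n)$. Now \eqref{eq:conservation} and the choice of $\Phi$ show that w.o.p.
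\begin{equation}\label{eq:telescope}
\begin{gathered}
\dv_q(\phi_n\cX_n)=W\big(-\ell_n+\chi(y_n)-\chi(y_{n+1})\big)+\frac{1-q}\theta+O(\delta_n),\\
\phi_n=\frac1\theta+O(\delta_n).
\end{gathered}
\end{equation}

Since $\Phi$ has compact support, \eqref{eq:ab} and the formulas above show that everywhere
\[
|\dv_q(\phi_n\cX_n)|\le C(W+t_n^2+v_n^2+v_{n+1}^2).
\]
The variables here and $\ell_n$ are controlled. So the errors in \eqref{eq:telescope} are $O(\delta_n)$ in every $L^p(\pr_q)$.

Put $\cY=W^{-1}\sum_{n=L_0}^{N-L_0}\phi_n\cX_n$ and sum \eqref{eq:telescope} over $n$. The terms with $\chi$ telescope, and $W^{-1}\sum_n\delta_n\le C(1+W^{-1/8}\tau)$. By Propositions \ref{prop:flat}$(3)$ and \ref{prop:last}, $X+\sum_{n=L_0}^{N-L_0}\ell_n$ is bounded in $L^p$. Therefore
\[
\dv_q\cY=X+(1-q)\tau+\xi_1,\qquad \cY X=-(\tau+\xi_2),
\]
with $\xi_1,\xi_2$ as stated. Apply \eqref{eq:parts} to $F(X)$.
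\end{proof}

\begin{proof}[Proof of Theorem B]
By rotation invariance, $\|G\mathsf f\|$ has the law of $\|\mathsf f\|\,\|Gf\|$ with independent factors, and $\log\|\mathsf f\|$ is bounded in every $L^p$. So it suffices to consider $X$ under $\pr_0$. By passing to subsequences we may treat two ranges of $\tau$ separately.

Suppose first that $\tau\le W^{1/8}$. Put $Y=(X+\tau)/\sqrt\tau$. The variables $\xi_i$ are bounded in $L^p$. So \eqref{eq:stein} and H\"older's inequality give, for each integer $m\ge0$,
\[
\expc Y^{m+1}=m\,\expc Y^{m-1}+O(\tau^{-1/2})\big(1+\expc|Y|^{m+1}\big),
\]
where the first term is absent for $m=0$. Induction over odd $m$ shows that all even moments are bounded. The recursion then shows that all moments converge to those of the standard normal law. This proves the theorem in the first range.

Now suppose that $\tau>W^{1/8}$. For an interval $J=[j,k]$ put $\Gamma_J=\log\|G_J(j;k)\|$, where $G_J$ is the Green function of the restriction of $H$ to $J$. Given $G$, the variable $W\|G\mathsf f\|^2/\|G\|_{\HS}^2$ is a convex combination of squares of independent standard normal variables. By Jensen's inequality,
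\begin{equation}\label{eq:HS}
\expc\big[\|G\mathsf f\|^q\,\big|\,G\big]\asymp\big(W^{-1/2}\|G\|_{\HS}\big)^q,\qquad|q|<1.
\end{equation}
Since $\|G\|\le\|G\|_{\HS}\le\sqrt W\|G\|$, it follows that $\log\|G\mathsf f\|-\Gamma_{[1,N]}$ is $O(\log W)$ in every $L^p$.

Split $[1,N]$ into intervals $J_1,\dots,J_m$, separated by single sites, such that
\[
\tfrac14W^{1/8}\le\tau_i:=\frac{|J_i|}{\theta W}\le W^{1/8}.
\]
The variables $\Gamma_{J_i}$ are independent. By the first range, $(\Gamma_{J_i}-\expc\Gamma_{J_i})/\sqrt{\tau_i}$ converges to the standard normal law with its moments, uniformly in $i$. So these variables can be coupled independently to standard normal variables, with centered errors that are $o(1)$ in $L^2$. Since $\sum_i\tau_i\sim\tau$, both conclusions of the theorem hold for $\sum_i\Gamma_{J_i}$.

Finally let $R=\Gamma_{[1,N]}-\sum_i\Gamma_{J_i}$. Form $m$ independent groups of blocks. The $i$-th group consists of the blocks inside $J_i$, together with $T_{n-1},V_n,T_n$ for the separating site $n$ that follows $J_i$. Apply Lemma \ref{lem:cut} at the separating sites adjacent to $J_i$. It shows that $R$ is within $C\log W$ in $L^2$ of a variable that does not depend on the $i$-th group. The Efron--Stein inequality gives
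\[
\Var R\le Cm\log^2W\le C\tau W^{-1/8}\log^2W=o(\tau).
\]
This completes the proof.
\end{proof}

\section{Proofs of Theorems A and C.}\label{sec:AC}

Take $F=1$ in \eqref{eq:stein}. This gives $\expc_qX=(q-1)\tau+O(1+W^{-1/8}\tau)$, locally uniformly in $q$. The left side is the derivative of $\log\expc_0e^{qX}$. Integrating from $0$ to $q$, we get in both cases
\begin{equation}\label{eq:mgf}
\log\expc_0e^{qX}=\Big(\frac{q^2}2-q\Big)\tau+O\big(1+W^{-1/8}\tau\big).
\end{equation}

\begin{proof}[Proof of Theorem A]
We have $\expc\|G\mathsf f\|^q=\expc\|\mathsf f\|^q\,\expc\|Gf\|^q$ and $\expc\|\mathsf f\|^q\asymp1$. So \eqref{eq:A} follows from \eqref{eq:mgf} and Proposition \ref{prop:variables}$(ii)$. The Hilbert--Schmidt version follows from \eqref{eq:HS}.

If $N/(W\log W)\to\infty$, powers of $W$ are negligible, and
\[
\tau^{-1}\log\expc\|G\|^q\to q^2/2-q,\qquad|q|<1.
\]
The limit is smooth and strictly convex. Its derivative equals $-\alpha$ at $q=1-\alpha$, and its Legendre transform at $-\alpha$ is $(1-\alpha)^2/2$. The G\"artner--Ellis argument \cite[Section 2.3]{DZ98} now gives \eqref{eq:upper} and \eqref{eq:lower}. Indeed, the upper bounds are Chebyshev's inequality. The lower bounds hold because $\tau^{-1}\log\|G\|\to-\alpha$ in probability under the law weighted by $\|G\|^{1-\alpha}$.

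For $W^{-1/2}\|Gf\|$ the same limit holds for all $q<1$ as soon as $N/W\to\infty$. This gives the last statement.
\end{proof}

\begin{proof}[Proof of Theorem C]
By Proposition \ref{prop:variables}$(iii)$, $d\mu_q/d\mu_0=Z(q)/Z(0)=\expc_0e^{qX}$. So the formula for the density is \eqref{eq:mgf}. Also $\mu_0(\IR)=W$.

For the lower bound on $\mu_0(\Delta)$, let $\Delta'$ be the middle half of $\Delta$ and write
\[
G_{[1,N]}(N;N)=\sum_j\frac{\psi_N^j(\psi_N^j)^t}{\lambda_j-E}.
\]
Proposition \ref{prop:last} with $q=0$ and Jensen's inequality give
\[
\expc\|G_{[1,N]}(N;N)\|_{\HS}^{1/2}\ge cW^{1/2},\qquad E\in\Delta'.
\]

For $E\in\Delta'$, the sum over $\lambda_j\notin\Delta$ has operator norm at most $C$, hence Hilbert--Schmidt norm at most $C\sqrt W$. The sum over $\lambda_j\in\Delta$ is the Hilbert transform of a matrix-valued measure of total variation $m=\sum_{\lambda_j\in\Delta}\|\psi_N^j\|^2$. We apply the weak type $(1,1)$ inequality with values in a Hilbert space \cite[Chapter II, \S5]{St70}. It shows that the Hilbert--Schmidt norm of this sum exceeds $s$ on a set of energies of measure at most $Cm/s$.

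Integrating over $\Delta'$, we obtain
\[
cW^{1/2}\le C\expc m^{1/2}+CW^{1/4}.
\]
Hence $\mu_0(\Delta)=\expc m\ge cW$.

For the last statement take $q=1$. The upper bound follows from $\mu_0(\Delta)\le W$. For the lower bound, apply the estimate just proved to a short subinterval containing a minimizer of $\tau$.
\end{proof}

\appendix

\section{Coercivity of the Reduced Action.}

\begin{lemma}\label{lem:coercive}
Let $|E|<2\sqrt3$, and let $\ell_n,t_n$ be real numbers indexed by a finite cycle. Put $\sigma_n=1+e^{2\ell_n}+e^{-2\ell_{n-1}}$, $v_n=E-e^{\ell_n}t_n-e^{-\ell_{n-1}}t_{n-1}$, and
\begin{align*}
A&=\sum_n\Big(\frac12\log\frac{\sigma_n}3+\frac{v_n^2}4+\frac{t_n^2}2-\frac{E^2}{12}\Big),\\
D&=\sum_n\Big(\min(\ell_n^2,|\ell_n|)+(t_n-E/3)^2+(v_n-E/3)^2\Big).
\end{align*}
Then $A\ge cD$, where $c>0$ does not depend on the length of the cycle.
\end{lemma}

\begin{proof}
Put $s_n=\sigma_n/3\ge1/3$ and $A_0=\frac12\sum_n\log s_n$. The function $\log\frac{1+e^x+e^y}3-\frac{x+y}3$ is convex and has a nondegenerate minimum, equal to $0$, at the origin. Take $(x,y)=(2\ell_n,-2\ell_{n-1})$ and sum over $n$. The linear terms cancel, so
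\begin{equation}\label{eq:A0}
A_0\ge c\sum_n\min(\ell_n^2,|\ell_n|).
\end{equation}

For real numbers $d_n$ put $m_n=\frac E6(1+d_n)$ and $\hat t_n=m_ne^{\ell_n}+m_{n+1}e^{-\ell_n}$. Then $\sum_n(v_nm_n+t_n\hat t_n)=E\sum_nm_n$. Completing the squares gives
\[
A=A_0+\sum_n\Big(\frac{(v_n-2m_n)^2}4+\frac{(t_n-\hat t_n)^2}2\Big)+\frac{E^2}{12}R,
\]
where
\[
R=\sum_n\Big(\frac{1-s_n}2+(1-s_n)d_n-\frac{s_nd_n^2}2-\frac{d_n^2+2d_nd_{n+1}}6\Big).
\]
We now choose $d_n$ so that $R\ge-A_0$.

The function $\omega(x)=(2x+1)/(x+2)$ is concave on $(0,\infty)$, and $\omega(x)\omega(1/x)=1$. Hence
\[
2d_nd_{n+1}\le\omega(e^{2\ell_n})d_n^2+\omega(e^{-2\ell_n})d_{n+1}^2,
\]
and
\[
1+\omega(e^{2\ell_n})+\omega(e^{-2\ell_{n-1}})\le1+2\omega\Big(\frac{3s_n-1}2\Big)=3k_n,\qquad k_n:=\frac{5s_n+1}{3s_n+3}.
\]
So $\sum_n(d_n^2+2d_nd_{n+1})\le3\sum_nk_nd_n^2$. With $d_n=(1-s_n)/(s_n+k_n)$ we get
\[
R+A_0\ge\frac12\sum_n\varphi(s_n),\qquad\varphi(s)=\log s-\frac{4(s-1)(2s+1)}{3s^2+8s+1}.
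\]
Here $\varphi(1)=0$ and
\[
\varphi'(s)=\frac{(s-1)^3(9s-1)}{s(3s^2+8s+1)^2}.
\]
Thus $\varphi\ge0$ on $[1/3,\infty)$, and therefore
\[
A\ge\Big(1-\frac{E^2}{12}\Big)A_0+\sum_n\Big(\frac{(v_n-2m_n)^2}4+\frac{(t_n-\hat t_n)^2}2\Big).
\]

Finally, $0<1+d_n\le C/\sigma_n$. So $2m_n$ and $\hat t_n$ are bounded smooth functions of $\ell_{n-1},\ell_n,\ell_{n+1}$, equal to $E/3$ at the origin. By \eqref{eq:A0}, the squares of their deviations from $E/3$ sum to at most $CA_0$. The lemma follows.
\end{proof}

\section{Cutting the Chain.}

\begin{lemma}\label{lem:cut}
For $j<n<k$, the $L^2$ norm of $\Gamma_{[j,k]}-\Gamma_{[j,n-1]}-\Gamma_{[n+1,k]}$ is at most $C\log W$.
\end{lemma}

\begin{proof}
We use the Wegner estimate of \cite{APSSS17}: for a GOE block $V$ and any fixed symmetric $B$,
\[
\pr\{\|(V-B)^{-1}\|>sW\}\le C/s.
\]
By the Schur complement formula,
\[
G_{[j,k]}(j;k)=G_{[j,n-1]}(j;n-1)\,T_{n-1}U^{-1}T_n\,G_{[n+1,k]}(n+1;k).
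\]
Here $U=V_n-B$ and
\[
B=E+T_{n-1}^tG_{[j,n-1]}(n-1;n-1)T_{n-1}+T_nG_{[n+1,k]}(n+1;n+1)T_n^t.
\]
By the Wegner estimate, $\log^+\|B\|$, $\log^+\|U\|$ and $\log^+\|U^{-1}\|$ are $O(\log W)$ in $L^2$. This bounds the positive part of the difference.

For the negative part, test the product on the top singular vectors of its two outer factors. These vectors are independent of $T_{n-1},V_n,T_n$. So it suffices to bound $\log^-|\langle x,U^{-1}x'\rangle|$, where the unit vectors $x,x'$ and the matrix $B$ are jointly independent of $V_n$. By rotation invariance take $x'=e_1$. Write
\[
U=\begin{bmatrix}u&\zeta^t\\ \zeta&\hat U\end{bmatrix},\qquad
\langle x,U^{-1}e_1\rangle=\frac{x^\parallel-\langle\hat U^{-1}x^\perp,\zeta\rangle}{u-\langle\zeta,\hat U^{-1}\zeta\rangle}.
\]
By the Wegner estimate for $\hat U$, the $\log^+$ of the absolute value of the denominator is $O(\log W)$ in $L^2$.

Given $x$, $B$ and $\hat U$, the numerator is Gaussian. Call its mean $m$. Its standard deviation is $s=W^{-1/2}\|\hat U^{-1}x^\perp\|$, and
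\[
1\le|x^\parallel|+\|x^\perp\|\le|m|+\sqrt W\,s\,\big(\|B\|+\|\hat U\|\big).
\]
Such a Gaussian variable has absolute value below $\delta\max(|m|,s)$ with probability at most $C\delta$. So the $\log^-$ of the absolute value of the numerator is also $O(\log W)$ in $L^2$.
\end{proof}

\end{document}
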